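\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb,amsfonts,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\f}{\mathscr{F}}
\newcommand{\cc}{\mathscr{C}}
\newcommand{\x}{\mathscr{X}}
\newcommand{\y}{\mathscr{Y}}
\newcommand{\lhf}{\mathbf{LH}\f}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sd}{sd}

\begin{document}

\title[Moore's conjecture and amenable groups]{Bocksteins, amenable groups and the failure of a conjecture of Moore}
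\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moore conjectured that a module over a torsion free group is projective as soon as it is projective over a subgroup of finite index. Aljadeff and Meir proved this for Kropholler's class $\lhf$, which contains all elementary amenable groups. We show that the conjecture is false for amenable groups: for every prime $p$ it fails for some finitely generated torsion free amenable group and a normal subgroup of index $p$. Moreover, such a counterexample exists in every Borel class of groups which contains the finitely generated torsion free elementary amenable groups. We also give a necessary and sufficient condition for the conclusion of the conjecture when the subgroup is normal of prime index: the Bockstein must be nilpotent on every complex of finite type. The counterexamples come from this criterion, from an embedding theorem for torsion free amenable groups, and from the boundedness theorem for well-founded trees.
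\end{abstract}

\maketitle

\section{Introduction and statement of results}

By a theorem of Serre (see \cite{Swan}), cohomological dimension does not change when one passes from a torsion free group to a subgroup of finite index. Moore suggested that the projective dimension of every module behaves in the same way. His conjecture was recorded by Chouinard \cite{Ch}.

\begin{conjecture}
Suppose that $H$ has finite index in $\Ga$ and contains all the elements of prime order of $\Ga$. Then every $\Z\Ga$-module whose restriction to $H$ is projective is itself projective.
\end{conjecture}

The case of finite groups follows from \cite{Ch}. Aljadeff, Cornick, Ginosar and Kropholler \cite{ACGK} treated finitely generated modules over groups in Kropholler's class $\lhf$, and Aljadeff \cite{Al} treated groups with torsion free profinite completion. Aljadeff and Meir \cite{AM} proved the conjecture for all modules over $\lhf$-groups. Emmanouil and Ren \cite{ER} extended this to the closure of the class of finite groups under $\mathbf{LH}$, Talelli's operation $\Phi$ and its flat version. As far as we know, no counterexample has been published.

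The theorem of Aljadeff and Meir covers all elementary amenable groups. Our main result is that it does not extend to amenable groups.

\begin{theorem}\label{main}
For every prime $p$ there are a finitely generated torsion free amenable group $\Ga$, a normal subgroup $H$ of index $p$, and a countable $\Z\Ga$-module $M$ which is projective over $H$ but not over $\Ga$. Moreover, for every ring $R$ in which $p$ is not invertible, $R\otimes M$ is projective over $RH$ and has infinite flat dimension over $R\Ga$.
\end{theorem}

The condition on $R$ cannot be weakened, since otherwise one can average over $\Ga/H$. To state the other results we fix $p$ and introduce some terminology.

\begin{enumerate}
\item A \emph{pair} $(\Ga,H)$ is a group $\Ga$ with an epimorphism $\chi:\Ga\to\Z/p$ whose kernel is $H$. Embeddings of pairs are required to respect $\chi$. The \emph{Bockstein} $\beta\in H^2(\Ga,\Z)$ is the inflation of the standard generator of $H^2(\Z/p,\Z)$.
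\item An \emph{augmented complex} over $\Ga$ is a chain complex
\[\cdots\to D_1\to D_0\stackrel{\epsilon}{\to}\Z\]
with every $D_i$ a free $\Z\Ga$-module. No exactness is assumed. It has \emph{finite type} if every $D_i$ is finitely generated. Its part in degrees at most $n$ is denoted by $D_{\le n}$.
\item An augmented complex $D$ maps to any free resolution of $\Z$, compatibly with the augmentations and uniquely up to homotopy. A class in $H^*(\Ga,\Z)$ \emph{vanishes on} $D$ if its image in the cohomology of $\Hom_\Ga(D,\Z)$ is zero.
\end{enumerate}

It is shown in \cite{AM} that nilpotency of $\beta$ is sufficient for the conclusion of Moore's conjecture, and that it is not necessary. The exact condition is the following.

\begin{theorem}\label{criterion}
For any pair $(\Ga,H)$ the following are equivalent.
\begin{enumerate}
\item[(a)] Every $\Z\Ga$-module which is projective over $H$ is projective.
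\item[(b)] On every augmented complex of finite type over $\Ga$, some power of $\beta$ vanishes.
\end{enumerate}
\end{theorem}

We therefore need a single complex of finite type which carries all the powers of $\beta$. The next theorem provides such a complex in any bounded range of degrees. Throughout, $\cc$ denotes either the class of countable torsion free amenable groups or the class of countable torsion free elementary amenable groups.

\begin{theorem}\label{embedding}
Let $(G,H)$ be a pair with $G\in\cc$, and let $n\ge0$. Then $(G,H)$ embeds in a pair $(G',H')$, with $G'\in\cc$, over which there is an augmented complex $D'$ of finite type with the following property: for every augmented complex $D$ over $G$ there is an augmentation preserving $G$-chain map $D_{\le n}\to D'_{\le n}$.
\end{theorem}

Leary \cite{L2} embedded every countable group in a group of type $FP_2$, and Bartholdi and Mikhailov \cite{BM} did the same for $FP_n$. Theorem \ref{embedding} gives only a relative form of the property $FP_n$. On the other hand it preserves amenability, torsion freeness and $\chi$.

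To reach all degrees at once we use descriptive set theory. Let $F$ be the free group of countably infinite rank, and let $\mathcal N\subseteq\{0,1\}^F$ be the compact space of its normal subgroups. Call an isomorphism closed class $\x$ of groups \emph{analytic} if $\{N\in\mathcal N:F/N\in\x\}$ is analytic, that is, a continuous image of a Borel subset of a Polish space. Every Borel class is analytic. Examples are the classes of torsion free groups and (by F{\o}lner's criterion) of amenable groups.

\begin{theorem}\label{analytic}
Let $\x$ be an analytic class which contains all finitely generated torsion free elementary amenable groups. Then the group $\Ga$ in Theorem \ref{main} can be chosen in $\x$.
\end{theorem}

Thus no class defined by a Borel condition can be put between $\lhf$ and the class of groups which satisfy the conjecture. Combining Theorem \ref{analytic} with \cite{AM} gives at once:

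\begin{corollary}
The finitely generated torsion free amenable groups which satisfy Moore's conjecture do not form an analytic class.
\end{corollary}

A second consequence concerns the length of the induction in \cite{AM}. Januszkiewicz, Kropholler and Leary \cite{JKL} showed that the classes $\mathbf H_\alpha\f$ are distinct for countable $\alpha$, and Fournier-Facio and Sun \cite{FS} gave torsion free examples. Elementary amenable groups already need arbitrarily high countable levels.

\begin{corollary}\label{height}
For every countable ordinal $\alpha$ there is a finitely generated torsion free elementary amenable group which is not in $\mathbf H_\alpha\f$.
\end{corollary}

\noindent\textbf{Remarks}
\begin{enumerate}
\item The proof of Theorem \ref{main} is an existence proof. We do not know whether $\Ga$ can be taken finitely presented, or of type $FP_\infty$.
\item The idea of finding an amenable group by showing that an ordinal rank is unbounded on elementary amenable groups is due to Wesolek and Williams \cite{WW}. They used a different rank, in order to reprove that not every amenable group is elementary amenable.
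\end{enumerate}

Section \ref{s:criterion} contains the proof of Theorem \ref{criterion}, and Section \ref{s:general} collects three lemmas on amenable groups. The main construction occupies Section \ref{s:construction}, and Theorem \ref{embedding} is deduced from it in Section \ref{s:embedding}. The remaining results are proved in Section \ref{s:failure}.

\section{Nilpotency of $\beta$ on complexes of finite type}\label{s:criterion}

In this section tensor products are over $\Z$ with the diagonal action, and they are totalized by direct sums. A subscript $\Ga$ denotes coinvariants. We shall use the following result.

\begin{theorem}[Benson and Goodearl \cite{BG}]\label{BG}
A flat $\Z\Ga$-module whose restriction to a subgroup of finite index is projective is a projective module.
\end{theorem}

Let $x$ be the generator of $\Ga/H$ with $\chi(x)=1$. Let $T$ be the exact cochain complex with $T^i=\Z[\Ga/H]$ for all $i\in\Z$, whose differential is $1-x$ on the even terms and $1+x+\dots+x^{p-1}$ on the odd terms. Its cocycles in each even degree form a copy of $\Z$. Consider the subcomplex
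\[U=(\cdots\to T^{-2}\to T^{-1}\to\Z),\]
with $\Z$ in degree $0$. Both $T$ and $U$ are contractible over $\Z$, and hence over $H$.

Let $U_k$ be the part of $U$ in degrees $\ge-2k$. It is quasi-isomorphic to $\Z$ placed in degree $-2k$. Since $\beta$ is represented by the extension $0\to\Z\to T^{-2}\to T^{-1}\to\Z\to0$, the inclusion $\Z=U_0\to U_k$ represents $\pm\beta^k$. So tensoring with $U$ inverts $\beta$, as in Rickard's construction of idempotent modules \cite{Ri}.

Let $D$ be an augmented complex of finite type, and regard $D^*=\Hom_\Ga(D,\Z\Ga)$ as a cochain complex of free left modules. Then $\Hom_\Ga(D,A)=(D^*\otimes A)_\Ga$ for every module $A$. In particular $\epsilon$ is a $0$-cocycle of $(D^*)_\Ga$.

\begin{lemma}\label{invert}
Some power of $\beta$ vanishes on $D$ if and only if the image of $\epsilon$ in $H^0((D^*\otimes U)_\Ga)$ is zero.
\end{lemma}

\begin{proof}
This group is the direct limit of the groups
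\[H^0((D^*\otimes U_k)_\Ga)\cong H^{2k}(\Hom_\Ga(D,\Z)),\]
and the image of $\epsilon$ in the $k$-th of them is the image of $\pm\beta^k$.
\end{proof}

\begin{proposition}\label{module}
If condition (b) of Theorem \ref{criterion} fails, then there is a countably generated $\Z\Ga$-module $M$ which is projective over $H$ and has $H_1(\Ga,M)\ne0$.
\end{proposition}

\begin{proof}
Take $D$ on which no power of $\beta$ vanishes, and put $P=D^*\otimes U$. This is a complex of countably generated free $\Z\Ga$-modules, and it is contractible over $H$. Hence the module $M$ of its $2$-cocycles is projective over $H$, and $\cdots\to P^0\to P^1\to M\to0$ is a free resolution. By Lemma \ref{invert}, $H_1(\Ga,M)=H^0(P_\Ga)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Proposition \ref{module} shows that (a) implies (b). Assume (b), and let $M$ be projective over $H$.

We first show that $H_1(\Ga,M)=0$. After adding a large free module we may assume that $M$ is free over $H$. Then $P=M\otimes T$ is a complex of free $\Z\Ga$-modules which is contractible over $H$. Its module of $2$-cocycles is $M$, so $H_1(\Ga,M)=H^0(P_\Ga)$. The complex $(P\otimes\Z[\Ga/H])_\Ga\cong P_H$ is exact, and $U_k/U_0$ is a bounded complex of copies of $\Z[\Ga/H]$. Passing to the limit over $k$, we see that
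\begin{equation}\label{iso}
H^0(P_\Ga)\longrightarrow H^0((P\otimes U)_\Ga)
\end{equation}
is an isomorphism.

Choose a basis of every $P^i$. Any $0$-cocycle $\epsilon$ of $P_\Ga$ lies in $Q_\Ga$ for some subcomplex $Q=(Q^0\to Q^1\to\cdots)$ of $P$ in which each $Q^i$ is spanned by finitely many basis elements. Since $Q_\Ga\to P_\Ga$ is injective, $\epsilon$ is a cocycle of $Q_\Ga$, and so it makes $Q^*$ an augmented complex of finite type. By (b) and Lemma \ref{invert}, $\epsilon$ becomes a coboundary in $(Q\otimes U)_\Ga$. Thus \eqref{iso} is also the zero map, and $H_1(\Ga,M)=0$.

If a $\Ga$-module $A$ is free over $\Z$, then $A\otimes M$ is projective over $H$, and therefore $\Tor_1^\Ga(A,M)=H_1(\Ga,A\otimes M)=0$. By dimension shifting, $\Tor_3^\Ga(A,M)=0$ for every $A$. Now $M\otimes T$ provides a projective resolution of $M$ of period two, so $\Tor_1^\Ga(A,M)=0$ for every $A$. Hence $M$ is flat, and Theorem \ref{BG} applies.
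\end{proof}

\section{Generalities on torsion free amenable groups}\label{s:general}

Aljadeff and Meir embed every pair in a pair whose kernel is acyclic, using the mitotic groups of \cite{BDH}. We need a version which stays inside $\cc$. A group $B$ is \emph{binate} if for every finitely generated subgroup $B_0$ there are a homomorphism $\varphi:B_0\to B$ and an element $u\in B$ such that $b=u\varphi(b)u^{-1}\varphi(b)^{-1}$ for all $b\in B_0$. Berrick \cite{Be} proved that binate groups are acyclic.

\begin{lemma}\label{binate}
Let $(G,H)$ be a pair with $G\in\cc$. There is a chain of embeddings $(G,H)=(G_0,H_0)\subseteq(G_1,H_1)\subseteq\cdots$, with union $(G_\infty,H_\infty)$, such that $G_\infty\in\cc$ and the union of Cartesian powers $\bigcup_iH_i^S$ is acyclic for every set $S$. In particular, the Bockstein of $(G_\infty,H_\infty)$ is not nilpotent.
\end{lemma}

\begin{proof}
Let $B_i$ be the group of functions $f:\Z\to G_i$ which are trivial near $-\infty$ and constant, with value in $H_i$, near $+\infty$. It is an ascending union of groups $G_i^{2m+1}\times H_i$. Put $G_{i+1}=B_i\rtimes\langle u\rangle$, where $u$ shifts functions to the left. Then $G_{i+1}\in\cc$. Embed $G_i$ as the functions supported at $0$, and extend $\chi$ by $\chi(fu^m)=\sum_k\chi(f(k))$.

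For $h\in H_i$ let $\varphi(h)$ be equal to $h$ on the positive integers and to $1$ elsewhere. Then $u,\varphi(h)\in H_{i+1}$ and $h=u\varphi(h)u^{-1}\varphi(h)^{-1}$. Applying this in every coordinate shows that $\bigcup_iH_i^S$ is binate. In particular $H_\infty$ is acyclic, so inflation from $\Z/p$ to $G_\infty$ is an isomorphism in integral cohomology.
\end{proof}

Call a permutation $f$ of $\Z^m$ a \emph{piecewise translation} if, for some $R$, the vectors $f(z)-z$ and $f^{-1}(z)-z$ depend only on the result of replacing each coordinate of $z$ by the nearest point of $[-R,R]$. Such permutations were studied by Bieri and Sach \cite{BS}. We include a proof of the fact we need.

\begin{lemma}\label{pet}
A group generated by piecewise translations of $\Z^m$ is elementary amenable.
\end{lemma}

\begin{proof}
Let $P$ be the group of homeomorphisms of the compact space $(\Z\cup\{\pm\infty\})^m$ of the form $f(z)=z+\delta_f(z)$, with $\delta_f$ a locally constant $\Z^m$-valued function. Every piecewise translation extends uniquely to an element of $P$.

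Let $S_r$ be the set of points with exactly $r$ infinite coordinates. It is $P$-invariant, the set $S_{\ge r}=\bigcup_{i\ge r}S_i$ is compact, and the points of $S_r$ are isolated in $S_{\ge r}$. Let $P_r$ be the subgroup of those $f$ for which $\delta_f$ vanishes on $S_{\ge r}$. Thus $P_0=1$ and $P_{m+1}=P$. For $f\in P_{r+1}$ the set $\{z\in S_{\ge r}:\delta_f(z)\ne0\}$ is compact and contained in $S_r$, hence finite. Restricting $f$ and $\delta_f$ to $S_r$ therefore embeds $P_{r+1}/P_r$ in the restricted wreath product of $\Z^m$ with the finitary symmetric group of $S_r$. This wreath product is abelian-by-(locally finite).
\end{proof}

The last lemma will remove torsion. For finite quotients it is the factorization property of right-angled Artin groups, and the proof is that of Schreve \cite{Sch}.

\begin{lemma}\label{raag}
Let $A$ be a finitely generated right-angled Artin group, and let $N$ be a normal subgroup with $A/N$ elementary amenable. Then $N$ contains a normal subgroup $N'$ of $A$ such that $A/N'$ is torsion free and elementary amenable.
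\end{lemma}

\begin{proof}
We use induction on the number of generators. Write $A=\langle A_1,a\mid[a,A_2]=1\rangle$, where $A_2\le A_1$ are generated by subsets of the standard generators. Choose $N_1\le N\cap A_1$, normal in $A_1$, with $B_1=A_1/N_1$ torsion free and elementary amenable. Let $B_2$ be the image of $A_2$, and let $B$ be the HNN extension $\langle B_1,a\mid[a,B_2]=1\rangle$. It is a quotient of $A$, it maps to $A/N$, and it retracts onto $B_1$.

Let $K$ be the kernel of $B\to A/N\times B_1$. Then $K$ meets each conjugate of $B_1$ trivially. As $B_1$ is torsion free, the same is true of every subgroup of $B$ which contains $K$ with finite index. Such a subgroup acts freely on the Bass--Serre tree, and so it is free.

The group $B/[K,K]$ is elementary amenable. Suppose that $b\in B$ and $b^k\in[K,K]$ with $k>0$. Then $K_1=\langle K,b\rangle$ is free, so its abelianization is torsion free, and $b\in[K_1,K_1]\le K$. The abelianization of $K$ is also torsion free, so $b\in[K,K]$. We may thus take for $N'$ the kernel of $A\to B/[K,K]$.
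\end{proof}

\section{Families of cocycles and abelian subgroups}\label{s:construction}

A \emph{cocycle} $c$ on a simplicial complex assigns a group element $c(v,w)$ to any two equal or adjacent vertices, so that $c(u,v)c(v,w)=c(u,w)$ whenever $\{u,v,w\}$ is a simplex. Let $\Lambda=\Z^d$, with basis $e_1,\dots,e_d$. A cocycle with values in $G^\Lambda$ is a family of $G$-valued cocycles $c_\bj$, $\bj\in\Lambda$. We show that in a larger group, after a change of basis at the vertices, the whole family takes its values in finitely many cosets of abelian subgroups.

Fix a pair $(G,H)$ with $G\in\cc$, a finite flag complex $L$ with totally ordered vertex set $V$, and subsets $J_v\subseteq\{1,\dots,d\}$ for $v\in V$. For a nonempty simplex $\sigma$, let $m(\sigma)$ be its least vertex, and let $J_\sigma=\bigcup_{v\in\sigma}J_v$.

\begin{proposition}\label{compress}
Let $c$ be a $G^\Lambda$-valued cocycle on $L$. Assume that $c_\bj(v,w)$ depends only on the coordinates of $\bj$ in $J_v\cup J_w$, and that $\chi(c_\bj(v,w))$ does not depend on $\bj$. Then $(G,H)$ embeds in a pair $(G',H')$, with $G'\in\cc$, in which there are elements $\phi(v,\bj)$ and finitely generated abelian subgroups $Z_\sigma$ such that
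\begin{equation}\label{key}
\phi(v,\bj)^{-1}\,c_\bj(v,w)\,\phi(w,\bk)\in Z_\sigma\,c_0(v,w)
\end{equation}
whenever $\sigma$ is a simplex, $v=m(\sigma)$, $w\in\sigma$, and $\bj,\bk\in\Lambda$ agree on $J_\sigma$.
\end{proposition}

The idea of placing different cocycles at different heights comes from Leary's generalization \cite{L1} of the groups of Bestvina and Brady \cite{BB}. The action used below is a variant, adapted to a height function, of the canonical completion of Haglund and Wise \cite{HW}.

Let $\GG\le G^\Lambda$ be the countable subgroup generated by the constant functions and the elements $c(v,w)$. Let $E$ be obtained from $\GG$ by adjoining generators $s_l$ and $a_{v,l}$, for $v\in V$ and $1\le l\le d$, subject to the following relations.
\begin{enumerate}
\item[(R1)] The $s_l$ commute with one another.
\item[(R2)] $s_l$ commutes with $c(v,w)$ if $l\notin J_v\cup J_w$.
\item[(R3)] For every simplex $\sigma$ and every $v\in\sigma$, the elements
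\[c(v,w)\,a_{w,l}\,c(w,v)\quad(w\in\sigma,\ 1\le l\le d),\qquad s_l\quad(l\notin J_\sigma)\]
commute with one another.
\end{enumerate}
For $f\in\GG$ the value $\chi(f(\bj))$ does not depend on $\bj$. This defines $\chi$ on $\GG$, and we extend it to $E$ by sending the new generators to $0$.

Killing $\GG$ maps $E$ onto a right-angled Artin group $A$. Its defining relations say that the $s_l$ commute, that $a_{v,l}$ commutes with $a_{w,l'}$ if $\{v,w\}$ is a simplex, and that $s_l$ commutes with $a_{w,l'}$ if $l\notin J_w$. Define the \emph{height} $h:E\to A\to\Lambda$ by $h(s_l)=h(a_{v,l})=e_l$. The group $G'$ will be a quotient of $E_0=\ker(h:E\to\Lambda)$.

We begin with an action of $A$. Put $\Theta=\Lambda\times\{0,1,2,\dots\}$ and $o=(0,0)\in\Theta$. Let $t_l$ be the translation of $\Theta$ by $(e_l,0)$. Let $\pi:\Theta\to\Theta-\{o\}$ be the bijection which sends $(0,i)$ to $(0,i+1)$ and fixes all other points. The permutations $t'_l=\pi t_l\pi^{-1}$ of $\Theta-\{o\}$ commute with one another, and $t_l'$ adds $e_l$ to the $\Lambda$-coordinate, just as $t_l$ does.

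For $y\in\Theta^V$ write $\supp y=\{u:y_u\ne o\}$, and let
\[\Omega=\{(\bj,y)\in\Lambda\times\Theta^V:\ \supp y\text{ is empty or a simplex of }L\}.\]
The \emph{height} of $(\bj,y)$ is the sum of $\bj$ and of the $\Lambda$-coordinates of all the $y_u$. Points with empty support are called \emph{origins}. There is exactly one origin $o_\bj$ of each height $\bj$. We denote by $\Omega_0$ the set of points of height $0$.

To each generator $x$ of $A$ we attach a set of vertices:
\[B(a_{v,l})=\{u:\{u,v\}\text{ is not a simplex}\},\qquad B(s_l)=\{u:l\in J_u\}.\]
Say that $x$ is \emph{blocked} at $(\bj,y)$ if $B(x)\cap\supp y\ne\emptyset$. A generator $x$ of height $e_l$ acts on $(\bj,y)$ as follows.
\begin{itemize}
\item If $x$ is blocked, it applies $t_l'$ to $y_u$, where $u$ is the least element of $B(x)\cap\supp y$.
\item If $x=a_{v,l}$ is not blocked, it applies $t_l$ to $y_v$.
\item If $x=s_l$ is not blocked, it adds $e_l$ to $\bj$.
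\end{itemize}
The result lies in $\Omega$ because $L$ is flag. Note that a blocked generator changes neither $\bj$ nor the support.

\begin{lemma}\label{actionA}
These rules define an action of $A$ on $\Omega$, in which $a\in A$ adds $h(a)$ to the height. If $N$ is the kernel of the action, then $A/N$ is elementary amenable.
\end{lemma}

\begin{proof}
The support can be changed only by some $a_{w,l}$, and only at $w$. Since $w\notin B(a_{w,l})$, every generator $x$ preserves $B(x)\cap\supp y$. Hence $x$ acts bijectively. In all three cases it adds $e_l$ to the height.

Suppose that a defining relation says that $x$ and $x'$ commute. If $x'=a_{w,l'}$, then $w\notin B(x)$. So $x'$ preserves $B(x)\cap\supp y$, and therefore does not change which rule $x$ follows or which coordinate it moves. The same holds with $x$ and $x'$ exchanged. If they move different coordinates, they commute. If they move the same one, then both translate $\bj$, or both use the maps $t$, or both use the maps $t'$. (The mixed case is excluded because $w\notin B(x)$.) Again they commute.

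Finally, regard $\Omega$ as a subset of $\Z^{d+(d+1)|V|}$ and extend the action by the identity. The generators become piecewise translations, and Lemma \ref{pet} applies.
\end{proof}

We lift this action to $G\times\Omega$. Each lift will have the form $(g,\omega)\mapsto(\ell g,\omega')$, where the \emph{label} $\ell\in G$ depends only on $\omega$. Let $m_w(y)=m(\supp y)$ if the support is not empty, and $m_w(y)=w$ if it is.
\begin{itemize}
\item $f\in\GG$ acts trivially on $\Omega$. Its label is $f(\bj)$ at $o_\bj$, and $1$ away from the origins.
\item All the labels of $s_l$ are $1$.
\item If $a_{w,l}$ sends $(\bj,y)$ to $(\bj,y')$, its label there is $c_\bj(m_w(y'),m_w(y))$.
\end{itemize}
The last label is $1$ when $a_{w,l}$ is blocked. Otherwise both of its arguments lie in the simplex $\supp y\cup\{w\}$.

\begin{lemma}
These rules define an action of $E$ on $G\times\Omega$.
\end{lemma}

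\begin{proof}
Relation (R1) is clear. Relation (R2) holds because $s_l$ sends $o_\bj$ to $o_{\bj+e_l}$, and $c_{\bj+e_l}(v,w)=c_\bj(v,w)$ for $l\notin J_v\cup J_w$.

For (R3), fix $v\in\sigma$ and put $b_{w,l}=c(v,w)a_{w,l}c(w,v)$. Conjugation changes the label of $a_{w,l}$ only for a move to or from an origin, and the other end of such a move has support $\{w\}$. It follows that in every case the label of $b_{w,l}$ is
\[c_\bj(m_v(y'),m_v(y)).\]
Two of the elements in (R3) commute on $\Omega$, so we have to compare the labels of their two products at a point $(\bj,y)$. There are three cases, apart from that of two generators $s_l$.

Suppose that one of the two elements is blocked. It has label $1$ and changes neither $\bj$ nor the support. The label of the other depends only on $\bj$ and on the supports before and after its move. So it is the same in both orders.

Suppose that the elements are $b_{w,l}$ and $b_{w',l'}$, and neither is blocked. The four supports which occur lie in $\supp y\cup\{w,w'\}$, which is a simplex since $L$ is flag. If one of them is empty, then all of them lie in $\{w,w'\}\subseteq\sigma$. In either case the four values of $m_v$ lie in one simplex, and the cocycle identity shows that the two labels agree.

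Suppose that the elements are $s_l$ and $b_{w,l'}$, and neither is blocked. Then $l\notin J_u$ for all $u\in\supp y\cup\sigma$. Hence the label of $b_{w,l'}$ is unchanged when $\bj$ is replaced by $\bj+e_l$.
\end{proof}

Let $\widetilde N$ be the inverse image of $N$ in $E$. It is contained in $E_0$. Its elements fix every point of $\Omega$, so their labels on $\Omega_0$ define a homomorphism $\lambda:\widetilde N\to G^{\Omega_0}$. The next lemma is the reason why amenability is preserved.

\begin{lemma}\label{finite}
The image of $\lambda$ lies in the restricted product $\bigoplus_{\Omega_0}G$.
\end{lemma}

\begin{proof}
Write $e\in\widetilde N$ as a word of length $R$ in the elements of $\GG$, the new generators and their inverses. Each letter changes each integer coordinate of $y$ by at most $1$. A point $(\bj,y)\in\Omega_0$ is determined by $y$. So for all but finitely many points of $\Omega_0$ there is a vertex $u$ such that $y_u$ has a coordinate of absolute value greater than $R$. Starting from such a point, $u$ stays in the support while the letters of $e$ are applied.

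As long as $u$ stays in the support, every letter preserves the quantity
\[c_\bj(u,m(\supp y))\,g\]
attached to $(g,\bj,y)$. For $a_{w,l}$ this is the cocycle identity, since one of the two supports involved contains the other. The generator $s_l$ changes $\bj$ only if $l\notin J_{u'}$ for all $u'\in\supp y$, and then $c_\bj(u,m(\supp y))$ is not affected. Elements of $\GG$ act trivially away from the origins. Since $e$ fixes $(\bj,y)$, its label there is $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compress}]
By Lemma \ref{finite} there is a homomorphism
\[\psi:\widetilde N\to\Z/p,\qquad\psi(e)=\sum_{\omega\in\Omega_0}\chi(\lambda(e)_\omega).\]
Let $f\in\GG$ and $e\in E$. The set $e^{-1}\Omega_0$ contains exactly one origin. So one coordinate of $\lambda(efe^{-1})$ is conjugate to a value of $f$, and the others are trivial. Thus $\psi(efe^{-1})=\chi(efe^{-1})$. It follows that $\psi-\chi$ vanishes on the kernel of $E\to A$. Hence it factors through a homomorphism $N\to\Z/p$, which kills $[N,N]$.

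The group $A/[N,N]$ is elementary amenable. By Lemma \ref{raag} there is a normal subgroup $N'\le[N,N]$ of $A$ with $A/N'$ torsion free and elementary amenable. Let $\widetilde N'$ be its inverse image in $E$. Then $\chi=\psi$ on $\widetilde N'$. Let $W$ consist of the elements of $\widetilde N'$ which act trivially on $G\times\Omega_0$. This is a normal subgroup of $E_0$, and we define
\[G'=E_0/W.\]
The group $G'$ is countable. It has the normal subgroup $\widetilde N'/W\le\bigoplus_{\Omega_0}G$, and the quotient embeds in $A/N'$. Hence $G'\in\cc$. Since $\psi$ vanishes on $W$, the map $\chi$ passes to $G'$. A constant function $g\in\GG$ has label $g$ at $o_0$, so the constants give an embedding $G\to G'$ which respects $\chi$.

Write $s^\bj=\prod_ls_l^{j_l}$ and $a_v^\bj=\prod_la_{v,l}^{j_l}$. For $f\in\GG$, the element $s^{-\bj}fs^\bj$ and the constant $f(\bj)$ lie in $\widetilde N'$ and have the same image under $\lambda$. So they are equal in $G'$.

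Let $\phi(v,\bj)$ be the image of $s^{-\bj}a_v^\bj\in E_0$. Take the abelian group generated by the elements in (R3), with $v=m(\sigma)$, and let $Z_\sigma$ be the image of its intersection with $E_0$. The left hand side of \eqref{key} is the image of
\[a_v^{-\bj}\,c(v,w)\,s^{\bj-\bk}\,a_w^\bk=\Bigl(a_v^{-\bj}\cdot s^{\bj-\bk}\cdot c(v,w)a_w^\bk c(w,v)\Bigr)\,c(v,w).\]
Here we used (R2), since $\bj-\bk$ vanishes on $J_\sigma$. The bracket has height $0$ and maps into $Z_\sigma$, while $c(v,w)$ maps to $c_0(v,w)$.
\end{proof}

\section{Embeddings and complexes of finite type}\label{s:embedding}

We now prove Theorem \ref{embedding}. Fix $(G,H)$ and $n$, and let $(G_i,H_i)$ be as in Lemma \ref{binate}.

Let $K$ be the following simplicial complex. Its vertices are the functions $\xi$ from a nonempty subset of $\{0,\dots,n\}$ to $G$, and its simplices are the chains under restriction. This is the barycentric subdivision of the join of $n+1$ copies of $G$, so its reduced homology vanishes below degree $n$. Left multiplication makes $C_*(K)$ a complex of free $\Z G$-modules. For every augmented complex $D$ over $G$ there is therefore an augmentation preserving chain map $D_{\le n}\to C_*(K)$. So it is enough to map $C_*(K)$ to a complex of finite type.

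Let $g(\xi)$ be the value of $\xi$ at the least element of its domain, and put $\bar\xi=g(\xi)^{-1}\xi$. Call the function $\chi\circ\bar\xi$ the \emph{colour} of $\xi$. There are finitely many colours, and we number them $1,\dots,d$. Choose integers $\nu(\xi)$ so that $\nu(\xi)=\nu(\eta)$ if and only if $\bar\xi=\bar\eta$.

The vertices of a simplex $\rho$ have distinct colours. We call the set $\tau$ of these colours the \emph{type} of $\rho$, and write $\rho_l$ for the vertex of colour $l$. The types form a finite simplicial complex $\Sigma$. Simplices of $K$ and of $\Sigma$ are oriented by the order of the colours. Say that $\bj\in\Lambda=\Z^d$ \emph{codes} $\rho$ if $j_l=\nu(\rho_l)$ for all $l\in\tau$.

If $\xi$ is a restriction of $\eta$, then $g(\eta)^{-1}g(\xi)$ is the value of $\bar\eta$ at the least element of the domain of $\xi$. Hence $g(\rho_l)^{-1}g(\rho_{l'})$ is determined by $\nu(\rho_l)$ and $\nu(\rho_{l'})$, and
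\[b(l,l')=\chi\bigl(g(\rho_l)^{-1}g(\rho_{l'})\bigr)\]
depends only on $l$ and $l'$.

Proposition \ref{compress} requires a cocycle for every $\bj$, including those which code nothing. To make room for these we replace the simplices of $\Sigma$ by larger complexes, in the spirit of Kan and Thurston \cite{KT}.

\begin{lemma}\label{model}
There are a finite flag complex $L=\bigcup_{\tau\in\Sigma}L_\tau$, with $L_{\tau'}\subseteq L_\tau$ for $\tau'\subseteq\tau$, a set of colours $J_v$ and a colour $r(v)$ for each vertex $v$, chains $z_\tau\in C_{|\tau|-1}(L_\tau)$, and a $G_\infty^\Lambda$-valued cocycle $c$ on $L$, such that:
\begin{enumerate}
\item if $v\in L_\tau$, then $J_v\subseteq\tau$ and $r(v)\in\tau$;
\item $\tau\mapsto z_\tau$ is an augmentation preserving chain map $C_*(\Sigma)\to C_*(L)$;
\item $\chi(c_\bj(v,w))=b(r(v),r(w))$ for all $\bj$;
\item if $\bj$ codes a simplex $\rho$ of type $\tau$, and $\{v,w\}$ is a simplex of $L_\tau$, then $c_\bj(v,w)=g(\rho_{r(v)})^{-1}g(\rho_{r(w)})$;
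\item $c_\bj(v,w)$ depends only on the coordinates of $\bj$ in $J_v\cup J_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\GG_\tau$ be the group of functions on $\Lambda$ which depend only on the coordinates in $\tau$ and take all their values in some $G_i$. We first construct finite complexes $L_\tau$, not necessarily flag, by induction on $|\tau|$. On $L_\tau$ the function $r$ will take values in $\tau$, the cocycle $c$ will take values in $\GG_\tau$, and (2), (3) and (4) will hold. For $\tau=\{l\}$ take one vertex $v$, with $r(v)=l$ and $z_\tau=v$.

Let $|\tau|>1$, and let $\partial L_\tau$ be the union of the $L_{\tau'}$ over the proper faces $\tau'$ of $\tau$. Fix $k\in\tau$ and a simplex $\rho^0$ of type $\tau$. For $l\in\tau$ define $\theta_l\in\GG_\tau$ by
\[\theta_l(\bj)=g(\rho_k)^{-1}g(\rho_l),\]
where $\rho$ is a simplex of type $\tau$ coded by $\bj$ if there is one, and $\rho=\rho^0$ otherwise. Consider the cocycle
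\[c'(v,w)=\theta_{r(v)}\,c(v,w)\,\theta_{r(w)}^{-1}\]
on $\partial L_\tau$. By (3), $\chi(c'_\bj(v,w))=0$ for all $\bj$. By (4), $c'_\bj$ is trivial whenever $\bj$ codes a simplex of type $\tau$. Thus $c'$ takes values in the subgroup $\HH=\bigcup_iH_i^S$ of $\GG_\tau$, where $S\subseteq\Z^\tau$ is the set of vectors which code no simplex of type $\tau$. By Lemma \ref{binate}, $\HH$ is acyclic.

The cocycle $c'$ is a principal $\HH$-bundle over $\partial L_\tau$, trivialized over the vertices. By attaching cells, we extend its classifying map to a homotopy equivalence from a larger complex to $B\HH$. The cells can be attached simplicially, as in the proof of \cite[Theorem 2C.5]{Ha}. After subdividing the new simplices, $\partial L_\tau$ is a full subcomplex. So $c'$ extends over an acyclic simplicial complex containing $\partial L_\tau$.

The alternating sum of the $z_{\tau'}$ over the facets of $\tau$ is a reduced cycle. It therefore bounds a chain $z_\tau$ in a finite subcomplex $L_\tau\supseteq\partial L_\tau$. Put $r(v)=k$ on the new vertices, and extend $c$ by $c(v,w)=\theta_{r(v)}^{-1}c'(v,w)\theta_{r(w)}$. Conditions (3) and (4) continue to hold because $c'$ takes values in $\HH$. We use disjoint sets of new vertices for different $\tau$. Then every simplex lies in a smallest $L_\tau$.

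Finally, pass to the barycentric subdivision, which is flag, and subdivide the chains $z_\tau$. Pull back $c$ and $r$ along a simplicial map which sends the barycentre of each simplex to one of its vertices. If $v$ is the barycentre of $\sigma$, let $J_v$ be the smallest $\tau$ for which $\sigma$ lies in $L_\tau$. Then (1)--(4) hold. If $v$ and $w$ are the barycentres of $\sigma\subseteq\sigma'$, then $c(v,w)$ is a value of the old cocycle on $\sigma'$. So it lies in $\GG_{J_w}$, which proves (5).
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding}]
Apply Proposition \ref{compress} to $(G_\infty,H_\infty)$ and the data of Lemma \ref{model}. Define a simplicial $G'$-complex $X$ as follows. Its vertices are the symbols $(\sigma,gZ_\sigma)$, where $\sigma$ is a simplex of $L$ and $g\in G'$. Its simplices are the sets
\[\bigl\{\bigl(\sigma_i,\ g\,c_0(m(\sigma_0),m(\sigma_i))Z_{\sigma_i}\bigr):0\le i\le q\bigr\},\]
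where $g\in G'$ and $\sigma_0\subsetneq\dots\subsetneq\sigma_q$. By the cocycle identity, a face of such a set has the same form. There are finitely many orbits of simplices. The stabilizer of a simplex fixes it pointwise and is conjugate into some $Z_\sigma$. Hence each $C_q(X)$ is a module of type $FP_\infty$.

Let $\rho$ be a simplex of $K$ of type $\tau$, and let $\bj$ code $\rho$. For a simplex $\sigma$ of $L_\tau$ put
\[f_\rho(\sigma)=\bigl(\sigma,\ g(\rho_{r(v)})\,\phi(v,\bj)\,Z_\sigma\bigr),\qquad\text{where }v=m(\sigma).\]
Two codes of $\rho$ agree on $\tau\supseteq J_\sigma$. So \eqref{key}, with $w=v$, shows that $f_\rho$ does not depend on $\bj$. In particular, if $\rho'$ is a face of $\rho$, then $f_{\rho'}$ is a restriction of $f_\rho$. Also $f_{\gamma\rho}=\gamma f_\rho$ for $\gamma\in G$.

We claim that $f_\rho$ is a simplicial map from the barycentric subdivision $\sd L_\tau$ to $X$. Given $\sigma_0\subsetneq\dots\subsetneq\sigma_q$ in $L_\tau$, put $w=m(\sigma_0)$ and $g=g(\rho_{r(w)})\phi(w,\bj)$. For $v=m(\sigma_i)$, Lemma \ref{model}(4) and \eqref{key} give
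\[g=g(\rho_{r(v)})\,c_\bj(v,w)\,\phi(w,\bj)\in g(\rho_{r(v)})\,\phi(v,\bj)\,Z_{\sigma_i}\,c_0(v,w).\]
Thus $f_\rho(\sigma_i)=(\sigma_i,\,g\,c_0(w,v)Z_{\sigma_i})$, which proves the claim. By Lemma \ref{model}(2), the formula $\rho\mapsto(f_\rho)_*(\sd z_\tau)$ now defines an augmentation preserving $G$-chain map $C_*(K)\to C_*(X)$.

Since $C_*(X)$ is a bounded complex of modules of type $FP_\infty$, there is a quasi-isomorphism $D'\to C_*(X)$ with $D'$ a nonnegative complex of finitely generated free $\Z G'$-modules. (Use induction on the length and mapping cones.) Give $D'$ the induced augmentation. As $C_*(K)$ is free over $\Z G$, our chain map lifts up to homotopy to $D'$, and the lift still preserves the augmentation.
\end{proof}

\section{Cases where the conjecture fails}\label{s:failure}

Let $(G,H)$ be a pair. A \emph{node of length $n$} is an augmented complex $D_n\to\dots\to D_0\to\Z$, with $D_i=(\Z G)^{r_i}$ and every $r_i$ finite, on which $\beta^k$ does not vanish for $0<2k\le n$. A truncation of a node is a node, because restriction from $D$ to $D_{\le m}$ is injective on cohomology in degrees $\le m$. So the nodes, with a root added, form a tree. An infinite branch of this tree is an augmented complex of finite type on which no power of $\beta$ vanishes.

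Ranks are defined as usual: a node has rank $\ge\alpha$ if, for every $\gamma<\alpha$, it has an extension by one term of rank $\ge\gamma$.

\begin{lemma}\label{monotone}
Let $(G,H)\subseteq(G',H')$ be an embedding of pairs, and let $D$ be a node of length $n$ and rank $\ge\alpha$ over $G$. Let $D'$ be an augmented complex of length $n$ whose terms are finite powers of $\Z G'$. If there is an augmentation preserving $G$-chain map $f:D\to D'$, then $D'$ is a node of rank $\ge\alpha$.
\end{lemma}

\begin{proof}
The class of $\beta^k$ on $D'$ pulls back under $f$ to its class on $D$. Hence $D'$ is a node. Given an extension $\partial:D_{n+1}\to D_n$ of $D$, extend $D'$ by $D'_{n+1}=\Z G'\otimes_{\Z G}D_{n+1}$, with the differential induced by $f_n\partial$. The inclusion $D_{n+1}\to D'_{n+1}$ extends $f$. The statement about ranks follows by induction on $\alpha$.
\end{proof}

\begin{proposition}\label{unbounded}
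For every countable ordinal $\alpha$ and every $n\ge0$, there is a node of length $n$ and rank $\ge\alpha$ over some countable torsion free elementary amenable group.
\end{proposition}

\begin{proof}
We use induction on $\alpha$, for all $n$ at once. For each $\gamma<\alpha$ choose such a group $G^\gamma$, with a node $D^\gamma$ of length $n+1$ and rank $\ge\gamma$. Let $G$ be the restricted direct product of all the $G^\gamma$ and of the group obtained from the pair $(\Z,p\Z)$ in Lemma \ref{binate}. Define $\chi$ on $G$ by adding the given maps. Then $G$ is countable, torsion free and elementary amenable, and its Bockstein is not nilpotent.

Take $G'$ and $D'$ from the elementary amenable case of Theorem \ref{embedding}. A free resolution of $\Z$ over $G$, truncated at degree $n$, maps to $D'_{\le n}$. Hence $D'_{\le n}$ is a node. Applying the theorem to the complex induced from $D^\gamma$, we see that $D^\gamma_{\le n}$ also maps to $D'_{\le n}$. Since $D^\gamma_{\le n}$ has rank $\ge\gamma+1$, Lemma \ref{monotone} shows that $D'_{\le n}$ has rank $\ge\alpha$.
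\end{proof}

Recall that a tree on a countable set $I$ is a set of finite sequences in $I$ which is closed under taking initial segments. These trees form a compact metrizable space. A tree is \emph{well-founded} if it has no infinite branch.

\begin{theorem}[Boundedness theorem, {\cite[Theorem 31.2]{Ke}}]\label{bounded}
The ranks of the trees in an analytic set of well-founded trees on $I$ are bounded by a countable ordinal.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{analytic}]
For Theorem \ref{main}, take $\x$ to be the class of all groups. Let $\mathcal A$ be the set of all $(N,\chi)\in\mathcal N\times\Hom(F,\Z/p)$ such that $\chi\ne0$, $\chi(N)=0$, the group $F/N$ is torsion free and amenable, and all its finitely generated subgroups belong to $\x$.

This set is analytic. Indeed, all the conditions but the last are Borel. The last says that $F/\theta^{-1}(N)\in\x$ for each of the countably many endomorphisms $\theta$ of $F$ which kill all but finitely many basis elements, and each map $N\mapsto\theta^{-1}(N)$ is continuous.

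Let $I$ be the set of finite matrices over $\Z F$. To $(N,\chi)\in\mathcal A$ assign the tree of those sequences $(\epsilon,\partial_1,\dots,\partial_n)$ in $I$ which define a node over $F/N$. For a fixed sequence, the property of being a complex depends only on which of finitely many elements of $F$ lie in $N$. The vanishing of $\beta^k$ on this complex $D$ is computed in $\Hom_{F/N}(D,U_k)$, so it depends only on the images of the matrices under $\chi$. The assignment is therefore continuous, and its image is an analytic set of trees.

Every pair whose group is countable, torsion free and elementary amenable occurs in $\mathcal A$. Lifting matrices to $\Z F$ does not change ranks. So by Proposition \ref{unbounded} no countable ordinal bounds the ranks of our trees, and by Theorem \ref{bounded} one of them has an infinite branch. Let $G=F/N$ be the corresponding group.

Proposition \ref{module} gives a countable $\Z G$-module $M$ which is projective over $\ker\chi$ and has $H_1(G,M)\ne0$. Homology commutes with directed unions of groups. Hence $H_1(\Ga,M)\ne0$ for some finitely generated subgroup $\Ga\le G$ on which $\chi$ is onto. The group $\Ga$ is torsion free, amenable and in $\x$. The module $M$ is projective over $H=\Ga\cap\ker\chi$ and is not projective over $\Ga$.

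It remains to change the coefficients. By the transfer, $p$ annihilates $H_1(\Ga,M)$. As $M$ is free over $\Z$, it follows that $H_1(\Ga,M)$ embeds in $H_1(\Ga,M/pM)$. The projective resolution of $M$ given by $M\otimes T$ has period two and splits over $\Z$. Tensoring it with $R$ we obtain, for every odd $i>0$,
\[\Tor_i^{R\Ga}(R/pR,\,R\otimes M)\cong R/pR\otimes_{\Z/p}H_1(\Ga,M/pM).\]
This is not zero if $p$ is not invertible in $R$. So $R\otimes M$, which is projective over $RH$, has infinite flat dimension over $R\Ga$.
\end{proof}

We finish with Kropholler's hierarchy. Here $\mathbf H_0\f$ is the class of finite groups, $\mathbf H_{\alpha+1}\f$ consists of the groups $G$ which have a finite dimensional contractible $G$-CW-complex with stabilizers in $\mathbf H_\alpha\f$, and unions are taken at limit ordinals.

\begin{proof}[Proof of Corollary \ref{height}]
Let $\y_0$ consist of the trivial group. For countable $\alpha>0$, let $\y_\alpha$ consist of the countable groups $G$ which admit an exact sequence
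\[0\to\Z[S_m]\to\dots\to\Z[S_0]\to\Z\to0,\]
where the $S_i$ are countable $G$-sets with stabilizers in $\bigcup_{\gamma<\alpha}\y_\gamma$. Three facts follow by induction on $\alpha$.

First, every countable torsion free group in $\mathbf H_\alpha\f$ lies in $\y_\alpha$. This is because a contractible complex on which a countable group acts contains a countable invariant acyclic subcomplex.

Second, $\y_\alpha$ is analytic. For fixed $m$, the actions and the differentials are described by a point of a Polish space, and exactness is a Borel condition on this point. Each stabilizer, presented as a quotient of $F$ by listing its elements, is a Borel function of the data. So the condition on the stabilizers is analytic, and it remains to project to $\mathcal N$ and take the union over $m$.

Third, groups in $\y_\alpha$ satisfy the conclusion of Moore's conjecture, by the argument of \cite[Section 4]{AM}. A module $M$ which is projective over a subgroup of finite index is projective over all the stabilizers. Tensoring the sequence with $M$ then gives a finite projective resolution, and this forces $M$ to be projective \cite[Section 2]{AM}.

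By the second and third facts and Theorem \ref{analytic}, some finitely generated torsion free elementary amenable group lies outside $\y_\alpha$. By the first, it lies outside $\mathbf H_\alpha\f$.
\end{proof}

\end{document}
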